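\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\LJ}{\mathrm{LJ}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\gys}{\mathrm{gys}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bl}{\mathfrak b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\MLT}{\mathcal M_{\mathrm{LT}}^{\mathrm{ca}}}

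\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\swapnumbers
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newcommand{\para}[1]{\medskip\refstepcounter{subsubsection}%
\noindent{\bf\thesubsubsection}\ {\it #1.}\ }

\title{Hard Lefschetz modulo $\ell$ on the Lubin--Tate tower and the nilpotent part of Vign\'eras' correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dat proved that, when $q$ has order $d$ modulo $\ell$, a Lefschetz operator on the Lubin--Tate tower realizes the nilpotent part of the mod $\ell$ Langlands correspondence for unipotent representations of $\GL_d(K)$. He expected the same for all irreducible representations. We prove this. With no condition on $\ell\neq p$, we prove his formula for all super-Speh representations and for all representations whose supercuspidal support is multiplicity free.
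\end{abstract}

\tableofcontents

\section{Main theorem}

Fix a non-archimedean local field $K$ with residue field $\mathbb F_q$ of characteristic $p$, a prime $\ell\ne p$, and a square root of $q$ in $\overline\ZZ_\ell$. Put $\Lambda=\overline{\mathbb F}_\ell$ and $G=\GL_d(K)$. Let $D$ be the central division algebra of invariant $1/d$ and $W_K$ the Weil group. For an irreducible smooth $\Lambda$-representation $\pi$ of $G$, Dat considers the complex
$$R_\pi=\RHom_{\ZZ_\ell G}\bigl(R\Gamma_c(\MLT,\ZZ_\ell),\pi\bigr)\bigl(\tfrac{1-d}{2}\bigr)[1-d],$$
where $\MLT$ is the Lubin--Tate tower of height $d$. The shift and twist are those of \cite{D3}, and they go with the unitary normalization of the Langlands correspondence. The total cohomology $R_\pi^*$ is a finite-dimensional representation of $D^\times\times W_K$. By \cite[Thm 2]{D3}, its Euler characteristic is
\begin{equation}\label{euler}
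[R_\pi]=\LJ(\pi)\otimes\sigma^{\sss}(\pi).
\end{equation}
Here $\LJ$ is the Langlands--Jacquet transfer of \cite{D2}, and $\sigma^\sss$ is the semisimple correspondence of Vign\'eras \cite{V3}.

The hyperplane class of the Gross--Hopkins period space gives an operator $L:R_\pi\to R_\pi[2](1)$, introduced in \cite{D4}. The full correspondence of Vign\'eras gives a nilpotent map $L(\pi):\sigma^\sss(\pi)\to\sigma^\sss(\pi)(1)$, recalled in \ref{corr}. We say that $\pi$ satisfies \emph{Dat's formula} if $\LJ(\pi)$ is, up to sign, the class of a semisimple representation $|\LJ(\pi)|$, and
\begin{equation}\label{dat}
(R_\pi^*,L)^{\sss}\simeq|\LJ(\pi)|\otimes(\sigma^{\sss}(\pi),L(\pi)).
\end{equation}
The semisimplification of a pair $(V,L)$ is defined in \cite[\S2.2]{D5}. It is determined by the classes of the $\ker L^k$ in the Grothendieck group.

\begin{main}\label{A}
Let $\ell\ne p$ and $d$ be arbitrary. An irreducible representation $\pi$ satisfies Dat's formula in each of the following cases.
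\begin{enumerate}
\item[(a)] It is super-Speh, that is, $\pi=Z(\Delta)$ for a supercuspidal segment $\Delta$ of any length.
\item[(b)] Its supercuspidal support is multiplicity free.
\end{enumerate}
\end{main}

\begin{main}\label{B}
Let $e$ be the order of $q$ modulo $\ell$. If $e\geq d$, every irreducible representation of $\GL_d(K)$ satisfies Dat's formula. If $1<e<d$, some irreducible representation does not.
\end{main}

Super-Speh representations are in bijection with the irreducible representations of $D^\times$, and with the indecomposable Weil--Deligne representations of dimension $d$. So case (a) realizes the whole mod $\ell$ Langlands correspondence of $D^\times$, nilpotent part included, for every $\ell\neq p$. It is a hard Lefschetz theorem: if $\Delta$ has length $m$, then $R_\pi^*$ lives in degrees $1-m,3-m,\dots,m-1$, and $L$ identifies each of these groups with the next.

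\medskip

The main theorem of \cite{D5} is the case where $e=d$ and $\pi$ is unipotent. Dat states there the expectation that the formula holds for all $\pi$ when $e=d$. He also indicates that his method reduces this to super-Speh representations, given that the cohomology of the tower is torsion free. Boyer has since proved torsion-freeness \cite{B2}, but we do not use it. To our knowledge, case (a) was available only for characters \cite{D5} and for supercuspidal representations \cite{D3}. The $\ell$-adic operator is studied in \cite{D4}, which does not control its divisibility by $\ell$. Unipotent representations for $e=1$ are studied in \cite{D6}. The integral categorical results of \cite{Z} concern parameters of Langlands--Shahidi type, which excludes segments of length at least $2$.

\medskip

Here is the idea of the proof. The complex $R_\pi$ is the cohomology of $\PP^{d-1}$ with coefficients in a sheaf attached to $\pi$. Each nonzero section of the bundle $\cO(1/d)$ on the Fargues--Fontaine curve defines a hyperplane, along which the monodromy of this sheaf lies in a mirabolic subgroup. Iterated Fourier transforms express the cohomology of these hyperplanes in terms of the derivatives of $\pi$. For $\pi$ super-Speh, this family is built from one sheaf having only scalar endomorphisms. That forces the composite of restriction and Gysin map, which is $L$, to be nondegenerate. A weak Lefschetz theorem then shows that there is no other cohomology. Case (b) follows from (a) by parabolic induction.

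The use of Fourier transforms on mirabolic moduli comes from the work of Drinfeld, Laumon \cite{La} and Frenkel--Gaitsgory--Vilonen \cite{FGV}. On the Fargues--Fontaine curve, the transform and its link with the Bernstein--Zelevinsky functors are due to Ansch\"utz and Le Bras \cite{AL}.

Section 2 contains the representation theory and Section 3 the geometry. The theorems are proved in Section 4.

\section{Representations attached to segments}

All representations are smooth with coefficients in $\Lambda$. We write $G_n=\GL_n(K)$ and $\nu=|\det|$. Normalized induction from block upper triangular subgroups is denoted by $\times$.

\subsection{Known results}

\para{Segments}\label{seg}
The following facts are in \cite[Ch.~III]{V1}, \cite[Ch.~V]{V2} and \cite{MS}. Throughout, $\rho$ is a supercuspidal representation of $G_r$. We put $\rho_i=\rho\nu^i$, and $o(\rho)$ is the number of isomorphism classes among the $\rho_i$.

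A segment $\Delta=[a,b]=(\rho_a,\dots,\rho_b)$ defines an irreducible subrepresentation $Z(\Delta)=Z[a,b]$ of $\rho_a\times\dots\times\rho_b$. Its nonzero Jacquet modules along maximal standard parabolic subgroups are the $Z[a,c-1]\boxtimes Z[c,b]$ with $a<c\leq b$. It is generic only if $a=b$. Its contragredient is attached to a segment of the same length.

Irreducible representations have a unique supercuspidal support, and they are classified by multisegments $\mm=\Delta_1+\dots+\Delta_t$. The class of $Z(\Delta_1)\times\dots\times Z(\Delta_t)$ does not depend on the order of the factors, and it contains $Z(\mm)$ once. If all the $\Delta_i$ consist of twists of $\rho$, every constituent of this product has at most $t$ segments.

A product is generic if and only if all its factors are. Cuspidal representations are generic. The supercuspidal support of a cuspidal representation which is not supercuspidal contains all the $\rho_i$, for some $\rho$.

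The category of representations is the product of blocks indexed by inertial classes of supercuspidal supports (\cite[IV.6.2]{V2}, \cite{SeS}). We write $\bl(\rho,m)$ for the block of $G_{mr}$ containing $\rho\times\dots\times\rho$.

\para{The correspondences}\label{corr}
We have $\LJ(Z(\Delta))=\pm\tau_\Delta$ with $\tau_\Delta$ irreducible, and $Z(\Delta)\mapsto\tau_\Delta$ is a bijection onto the irreducible representations of $D^\times$. The map $\LJ$ commutes with reduction modulo $\ell$ and kills properly induced representations. See \cite{D2}.

The parameter $\sigma_i=\sigma_0(i)$ of $\rho_i$ is irreducible of dimension $r$, and it determines $\rho_i$. The pair attached to $Z[a,b]$ is $\bigoplus_{i=a}^b\sigma_i$, with the operator which maps $\sigma_i$ isomorphically onto $\sigma_{i-1}(1)$ for $i>a$ and kills $\sigma_a$. The pair attached to $Z(\mm)$ is the sum of those of its segments \cite{V3}.

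\para{The mirabolic subgroup}\label{mir}
Fix a nontrivial character $\psi:K\to\Lambda^\times$. Let $P_n\subset G_n$ be the stabilizer of the first basis vector $e_1$. Then $P_{n+1}=G_n\ltimes U$ with $U=\mathrm{Hom}(K^n,K)$, and $P_n$ fixes the character $u\mapsto\psi(u(e_1))$ of $U$. Let $\Psi^+$ be inflation from $G_n$ to $P_{n+1}$. For a representation $V$ of $P_n$, put $\Phi^+V=\ind_{P_nU}^{P_{n+1}}(V\otimes\psi)$, with unnormalized compact induction.

Every representation $V$ of $P_n$ has a filtration with quotients
$$(\Phi^+)^{k-1}\Psi^+V^{(k)},\qquad 1\le k\le n,$$
and the derivatives $V\mapsto V^{(k)}$ are exact (\cite{BZ}, \cite[III.1]{V1}). For a representation of $G_n$, the $k$-th derivative is, up to an unramified twist, the space of Whittaker coinvariants for $G_k$ in the Jacquet module of type $(k,n-k)$. In particular,
\begin{equation}\label{spehmir}
Z[0,m-1]|_{P_{mr}}\simeq(\Phi^+)^{r-1}\Psi^+\pi'\qquad(m\geq2),
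\end{equation}
where $\pi'$ is an unramified twist of $Z[1,m-1]$.

\subsection{A resolution}

\begin{prop}\label{resol}
For $m\ge2$ there is an exact sequence
$$0\to Z[0,m-1]\to I_1\to\dots\to I_{m-2}\to v\to0$$
in which $I_a=\xi_a\times Z[a,m-1]$, with $\xi_a$ of finite length in $\bl(\rho,a)$, and $v$ is not generic.
\end{prop}

\begin{proof}
We use the complex of Deligne--Lusztig and Aubert \cite{Au}. For the trivial representation, compare \cite[\S6]{SS}.

Put $\pi=Z[0,m-1]$ and $\Sigma=\{1,\dots,m-1\}$. For $J\subset\Sigma$, cut $[0,m-1]$ between $k-1$ and $k$ for each $k\in\Sigma\setminus J$. Let $Q_J$ be the corresponding standard parabolic subgroup, with unipotent radical $U_J$. Then $\iota_J=\Ind_{Q_J}^{G_{mr}}\pi_{U_J}$ is the product, in increasing order, of the $Z(\Delta)$ over the pieces $\Delta$. For $J\supset J'$, the projection $\pi_{U_J}\to\pi_{U_{J'}}$ gives a map $\iota_J\to\iota_{J'}$. With the usual signs we obtain a complex $C[0,m-1]$, with $\iota_J$ in degree $|\Sigma\setminus J|$.

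We show by induction on $m$ that its cohomology is concentrated in degree $m-1$. Let $Q$ be a maximal standard parabolic subgroup. Its Jacquet functor $r_Q$ kills the complex unless $Q$ has type $(ar,(m-a)r)$, so assume this. Order the double cosets $Q_\emptyset wQ$ so that all initial unions are closed. Filter each space of functions $\iota_J$ by vanishing on these unions. The differentials preserve this filtration. On $\iota_J$ it is the filtration of the geometric lemma, each $Q_JwQ$ appearing at the step of its closed $(Q_\emptyset,Q)$-coset.

By the geometric lemma and \ref{seg}, the nonzero graded pieces of the complex $r_QC[0,m-1]$ are indexed by the subsets $A\subset[0,m-1]$ with $a$ elements. The set $J$ contributes to the piece $A$ if and only if it contains no $k$ with $k-1\notin A$ and $k\in A$. Its contribution is then
$$\prod_\Delta Z(\Delta\cap A)\boxtimes\prod_\Delta Z(\Delta\setminus A).$$
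For all such $J$, the group $w^{-1}Q_Jw$ has the same intersection with the unipotent radical of $Q$. So the differentials are again those given by projections between Jacquet modules.

Suppose some $k$ satisfies $k-1\in A$ and $k\notin A$. Removing $k$ from $J$ then induces an isomorphism, and the piece is acyclic. Otherwise $A=[m-a,m-1]$, and the piece is $C[m-a,m-1]\boxtimes C[0,m-a-1]$ with degrees raised by one. By induction its cohomology is in degree $m-1$.

Hence, in degrees less than $m-1$, the cohomology of $C[0,m-1]$ has only cuspidal constituents. These are generic, while $\iota_J$ is not generic for $J\ne\emptyset$. So this cohomology vanishes.

Now filter $C[0,m-1]$ by $a=\max(\Sigma\setminus J)$, with $a=0$ for $J=\Sigma$. The piece $a=0$ is $I_0=\pi$. For $a>0$, the piece has cohomology only in degree $a$, equal to $I_a=\xi_a\times Z[a,m-1]$ with $\xi_a=\cH^{a-1}C[0,a-1]$. The spectral sequence gives a complex $0\to I_0\to\dots\to I_{m-1}$, exact except at $I_{m-1}$. Take for $v$ the image of $I_{m-2}$ in $I_{m-1}$. It is not generic, since $I_{m-2}$ has the factor $Z[m-2,m-1]$.
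\end{proof}

\subsection{Multiplicity free supports}\label{regular}

Assume $1\leq m\le o(\rho)$. Put $\widetilde\Sigma=\Sigma=\{1,\dots,m-1\}$ if $m<o(\rho)$, and $\widetilde\Sigma=\Sigma\cup\{0\}=\ZZ/m$ if $m=o(\rho)$. Let $\cP$ be the set of subsets of $\widetilde\Sigma$ with at most $m-1$ elements.

For $I\in\cP$, joining $\rho_{k-1}$ to $\rho_k$ for each $k\in I$ gives a multisegment $\mm_I$ with $m-|I|$ segments. The $\pi_I=Z(\mm_I)$ are all the irreducible representations with support $\rho_0+\dots+\rho_{m-1}$. Let $\iota_I$ be the product of the $Z(\Delta)$ for $\Delta$ in $\mm_I$, in any order. Part (i) below extends \cite[\S2.1]{D5} to all $\rho$.

\begin{lem}\label{comb}
\begin{enumerate}
\item[(i)] $[\iota_I]=\sum_{J\in\cP,\,J\supset I}[\pi_J]$.
\item[(ii)] Let $I\subset\Sigma$ and $k\in\Sigma\setminus I$. Let $\pi'$ and $\pi''$ be attached to the parts of $\mm_I$ in $[0,k-1]$ and in $[k,m-1]$. The constituents of $\pi'\times\pi''$ are the $\pi_J$ with $J\setminus\{0,k\}=I$, each occurring once. Moreover $\pi_{I\cup\{k\}}$ is a subrepresentation of $\pi'\times\pi''$ and a quotient of $\pi''\times\pi'$.
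\end{enumerate}
\end{lem}

\begin{proof}
Call \emph{word} an ordering $w$ of $\rho_0,\dots,\rho_{m-1}$, seen as a constituent of a Jacquet module of type $(r,\dots,r)$. Let $J(w)$ be the set of $k\in\widetilde\Sigma$ such that $\rho_{k-1}$ precedes $\rho_k$. By the geometric lemma, $w$ occurs in $\iota_I$ once if $I\subset J(w)$, and not at all otherwise. By \ref{seg}, a constituent of $\iota_\emptyset$ without a word is cuspidal. It is then generic, so it is $\pi_\emptyset$ and occurs in no other $\iota_I$. Thus $\iota_\emptyset$ is multiplicity free.

We have $[\iota_J]\le[\iota_I]$ for $J\supset I$. Suppose $w$ occurs in $\pi_J$. Then $J\subset J(w)$. Also $\pi_J$ occurs in $\iota_{J(w)}$, so counting segments gives $|J|\ge|J(w)|$. Hence $J=J(w)$, and (i) follows.

The first claim in (ii) follows from (i) by M\"obius inversion. By Frobenius and Casselman reciprocity, an irreducible subrepresentation of $\pi'\times\pi''$, or an irreducible quotient of $\pi''\times\pi'$, has $\pi'\boxtimes\pi''$ in its Jacquet module. So it has a word $w$ in which all of $[0,k-1]$ precedes $[k,m-1]$. Then $k\in J(w)$ and $0\notin J(w)$.
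\end{proof}

\section{The cohomology complex}

We work with small v-stacks over $\overline{\mathbb F}_q$, and we write $\cD(-)$ for $D_{\text{\'et}}(-,\Lambda)$ with its standard t-structure \cite{Sc,FS}. All operations are derived. Let $C$ be a completed algebraic closure of $K$. A subscript $C$ denotes the product with $\Spd C$. The pullback $\cD(Y)\to\cD(Y_C)$ is fully faithful \cite[Thm 19.5]{Sc}, and we treat it as an inclusion. For the classifying stack of a locally pro-$p$ group, both categories are the derived category of smooth representations \cite[V.1.1]{FS}.

\subsection{The period space}

\para{Bundles of degree one}\label{bundles}
Let $B_n=[*/D_n^\times]$ classify the bundles $\cE$ on the Fargues--Fontaine curve which are fibrewise isomorphic to $\cO(1/n)$. The classification of bundles has the following consequences at a geometric point.
\begin{itemize}
\item[--] A subsheaf $\cE'\subset\cE$ of colength one is semistable of slope $0$, hence trivial.
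\item[--] If $a<n$, any $a$ sections which are independent over $K$ span a subbundle $\cO^a$, with quotient $\cO(1/(n-a))$.
\item[--] A non-split extension of $\cO(1/n)$ by $\cO$ is isomorphic to $\cO(1/(n+1))$.
\end{itemize}

Put $X=\mathrm{Div}^1=[\Spd C/W_K]$. Let $\PP_n$ classify the inclusions $\cE'\subset\cE$ such that $\cE$ is in $B_n$ and $\cL=\cE/\cE'$ is a line bundle on a divisor of degree one. There are maps
$$f:\PP_n\to B_n\times X,\qquad g:\PP_n\to[*/G_n].$$
The first is a projective bundle, and the second records $\cE'$. For any smooth representation $\pi$ of $G_n$, put
$$R(\pi)=f_*g^*\pi\,[n-1](\tfrac{n-1}{2})\in\cD(B_n\times X).$$
We write $R^j(\pi)$ for its cohomology and $L$ for the cup product with $c_1(\cL)$.

The sheaf $g^*\nu^{1/2}$ is the pullback of a character of $D_n^\times$ tensored with $\Lambda(\frac12)$. This is the usual action on the connected components of the tower; see the twisting formula in \cite[\S3.2]{D5}.

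\para{Comparison with the tower}\label{compare}
The $G_n$-torsor on $\PP^{n-1}_C$ defined by $g$ is the Lubin--Tate space at infinite level, with its period map. Its quotient by $D_n^\times$ is Drinfeld's space. Thus $\PP_n\times_X\Spd C\to[*/G_n]_C$ is smooth of dimension $n-1$. See \cite{SW} and \cite[IX.3, IX.7]{FS}.

Put $\Gamma=R\Gamma_c(\MLT,\Lambda)[n-1]$. The projection formula and Poincar\'e duality give
\begin{equation}\label{two}
R(\pi)\simeq\Gamma\otimes^{\mathbf L}_{G_n}\pi,\qquad R(\pi)\simeq\varinjlim_J\RHom_{G_n}(\Gamma^J,\pi),
\end{equation}
up to Tate twists, where $J$ runs over the open pro-$p$ subgroups of $D_n^\times$.

The cohomology of $\Gamma$ lies in degrees $[0,n-1]$. It is compactly induced from $\ker(\mathrm{val}\circ\det)$, and its component in each block is finitely generated \cite[\S2.1]{D3}. That component is therefore fixed by a small $J$. So for $\pi$ in a block, the second formula reads $R(\pi)\simeq\RHom_{G_n}(\Gamma,\pi)$. For $\pi$ irreducible, $R(\pi)$ is thus the complex $R_\pi$ of Section 1, and $L$ is Dat's operator up to sign. Comparing the two formulas gives, for $\pi$ of finite length,
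\begin{equation}\label{dual}
\dim R^j(\pi)=\dim R^{-j}(\pi^\vee).
\end{equation}

\subsection{Support and amplitude}

\begin{lem}\label{support}
\begin{enumerate}
\item[(i)] If $\pi$ is irreducible and $R(\pi)\ne0$, then $\pi$ has the supercuspidal support of a super-Speh representation.
\item[(ii)] Let $\pi_2\in\bl(\rho,m)$ with $m\geq1$, and let $\pi_1$ be any representation of $G_k$ with $r\nmid k$. Then $R(\pi_1\times\pi_2)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The complex $R(\pi)$ is the restriction to $B_n$ of a Hecke transform of $\pi$, extended by zero to $\mathrm{Bun}_n$. Excursion operators commute with Hecke operators \cite[IX.5]{FS}. So a $D_n^\times$-constituent $\tau$ of $R^*(\pi)$ has the same Fargues--Scholze parameter as $\pi$. By \ref{corr} and (\ref{euler}), $\tau$ also occurs in some $R^*(Z(\Delta))$. Thus $\pi$ and $Z(\Delta)$ have the same Fargues--Scholze parameter. This parameter is $\sigma^\sss$, by \cite[IX.7.3, IX.7.4]{FS} and the lifting of supercuspidal representations to characteristic zero. It determines the supercuspidal support.

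(ii) Suppose not. By Frobenius reciprocity, for some block $\bl$ the Jacquet module of $\Gamma_\bl$ has a nonzero summand on which the second factor acts through $\bl(\rho,m)$. The top cohomology of this summand is finitely generated, so it has an irreducible quotient $\pi_1'\boxtimes\pi_2'$. Then $R(\pi_1'\times\pi_2')\ne0$, and (i) forces $r\mid k$.
\end{proof}

\begin{prop}\label{amplitude}
For every $\pi$ in $\bl(\rho,m)$, admissible or not, $R(\pi)$ lies in degrees $[1-m,m-1]$. In particular, $R^{1-m}$ is left exact and $R^{m-1}$ is right exact on this block.
\end{prop}

\begin{proof}
Put $\bl=\bl(\rho,m)$, and let $j$ be the top cohomological degree of the component of $\Gamma$ in the contragredient block. By (\ref{two}), applied to both $\rho$ and $\rho^\vee$, it suffices to show that $j\le m-1$.

The first formula in (\ref{two}) shows that $R^j$ is right exact on $\bl$. By finite generation, it is nonzero on some irreducible $\pi\in\bl$. This $\pi$ is a quotient of a parabolically induced representation $i_Q\kappa$, where $\kappa$ is an irreducible cuspidal representation of a Levi subgroup $M$ with $t\le m$ factors.

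Let $Z_0\simeq\ZZ^t$ be the central subgroup of $M$ generated by a uniformizer in each factor. It acts on $\kappa$ by a character $\omega$. The coefficients of $\kappa^\vee$ are compactly supported modulo $Z_0$. So $\kappa^\vee$ embeds in $\ind_{Z_0U}^M\omega^{-1}$ for a small open pro-$p$ subgroup $U$. Dually, $\kappa$ is a quotient of $\mathcal I=\Ind_{Z_0U}^M\omega$. By right exactness, the complex
$$\RHom_{G_{mr}}(\Gamma,i_Q\mathcal I)=\RHom_{Z_0}\bigl((r_Q\Gamma)^U,\omega\bigr)$$
has nonzero cohomology in degree $j$.

The cohomology of $(r_Q\Gamma)^U$ lies in degrees $\ge0$. It is compactly induced from $Z_0\cap\ker(\mathrm{val}\circ\det)\simeq\ZZ^{t-1}$, so it has projective dimension at most $t-1$ over $Z_0$. Hence $j\le t-1\le m-1$.
\end{proof}

\subsection{Hyperplane sections}

In this subsection we pull back along $\Spd C\to X$, keeping the notation $\PP_n$, $f$, $g$. This forgets the action of $W_K$ and the Tate twists, and $R(\pi)$ becomes an object of $\cD(B_n)$.

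\para{The Fourier transform}\label{fourier}
Let $V_n\to B_n$ classify the sections $s$ of $\cE$. Let $j:Y_n\to V_n$ be the locus where $s\neq0$, with projection $y:Y_n\to B_n$. By \cite[II.2.5]{FS},
$$Y_n=[\Spd\overline{\mathbb F}_q((t))/D_n^\times].$$
So a sheaf on $Y_n$ has an underlying smooth representation of the Galois group of $\overline{\mathbb F}_q((t))$. In particular, for a representation $M$ of $D_n^\times$, \emph{every subsheaf of $y^*M$ is the pullback of a subrepresentation}. We use this on $Y_n$ only; it is false on $Y_{n,C}$.

Let $V_n^\vee\to B_n$ classify the extensions $0\to\cO\to\widetilde\cE\to\cE\to0$. By \ref{bundles}, the complement of its zero section is $Y_{n+1}$. Write $j':Y_{n+1}\to V_n^\vee$ and $y':Y_{n+1}\to B_n$ for the resulting maps.

On $V_n\times_{B_n}V_n^\vee$, the lifts of $s$ to $\widetilde\cE$ form a $K$-torsor, which $\psi$ turns into a rank one local system $\Lambda_\psi$. Ansch\"utz and Le Bras \cite{AL} prove, for any bundle with positive slopes over a small v-stack, that the Fourier transform is an equivalence. Here it is
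$$\mathrm F=\mathrm{pr}_{2!}(\mathrm{pr}_1^*(-)\otimes\Lambda_\psi)[1]:\ \cD(V_n)\to\cD(V_n^\vee).$$
We put
$$\Phi=j'^*\,\mathrm F\,j_!:\cD(Y_n)\to\cD(Y_{n+1}),\qquad\Psi=y'^*:\cD(B_n)\to\cD(Y_{n+1}).$$
The same formulas define these functors over $C$.

\begin{lem}\label{Phi}
\begin{enumerate}
\item[(i)] The functor $\Phi$ is t-exact on $\cD(Y_n)$.
\item[(ii)] If $y_!\cG=0$, then $\End(\Phi\cG)=\End(\cG)$.
\item[(iii)] If $\tau$ is an irreducible representation of $D_n^\times$, then $\End(\Psi\tau)=\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\cG$ be a sheaf on $Y_n$. A sheaf on $Y_{n+1}$ is detected by its stalk at a geometric point of rank one. There, the stalk of $\Phi\cG$ is $R\Gamma_c(\DD^*,\cG\otimes\Lambda_\psi)[1]$, where $\DD=\BC(\cE)$ is the space of sections of $\cE$, a perfectoid open disc, and $\DD^*=\DD\setminus\{0\}$. We must show that $H^0_c$ and $H^2_c$ vanish. Passing to a filtered colimit, we may assume that $\cG$ comes from a finite-dimensional Galois representation. Then $H^0_c=0$, because $\DD^*$ is connected and not quasicompact.

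Suppose $H^2_c\ne0$. By duality, $\Lambda_\psi^{-1}$ is a quotient of $\cG$ on $\DD^*$. So it is given by a character of the Galois group of a finite extension $\overline{\mathbb F}_q((t'))$ of $\overline{\mathbb F}_q((t))$. In the corresponding covering of $\DD^*$, the preimage of a smaller punctured disc is a punctured disc, hence connected. But $\Lambda_\psi$ extends to $\DD$, so it is trivial near $0$. The character is therefore trivial, and $\Lambda_\psi$ is trivial on $\DD$. This is impossible, since the $K$-torsor defining it is $\BC(\widetilde\cE)\to\BC(\cE)$, whose source is a disc.

(ii) The restriction of $\mathrm Fj_!\cG$ to the zero section is $y_!\cG[1]=0$. Hence $\mathrm Fj_!\cG=j'_!\Phi\cG$. The functors $j_!$, $j'_!$ and $\mathrm F$ are fully faithful.

(iii) Dualizing a modification $\cO^n\subset\cE$ identifies the fibre of $y'$ over $C$ with $(\mathbb A^1_C\setminus K^n)/K^n$. This space is connected, so $\End(y'^*\tau)=\End(\tau)$.
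\end{proof}

\para{The incidence locus}
Let $n\ge2$. On $Y_n\times_{B_n}\PP_n$, the section $s$ induces a section of $\cL$. Let $\HH_n$ be its zero locus, that is, the locus where $s$ lies in $\cE'$. It is a family of hyperplanes $h:\HH_n\to Y_{n,C}$. It has two other descriptions:
\begin{equation}\label{incidence}
\HH_n=\PP_n\times_{[*/G_n]}[*/P_n]=Y_n\times_{B_{n-1}}\PP_{n-1}.
\end{equation}
The first views $s$ as a nonzero vector of $H^0(\cE')$. The second records $\cE'/\cO s\subset\cE/\cO s$.

Let $g':\HH_n\to[*/P_n]$ be the projection. For a representation $V$ of $P_n$, put
$$S(V)=h_*g'^*V[n-2]\in\cD(Y_{n,C}),$$
with cohomology sheaves $S^j(V)$. The operator $L$ acts on it. For a representation $\pi$ of $G_n$, let $A(\pi)$ be the direct image with proper supports of $g^*\pi[n-1]$ from the complement of $\HH_n$ to $Y_{n,C}$. There is a triangle
\begin{equation}\label{triangle}
A(\pi)\to y^*R(\pi)\xrightarrow{\ \res\ }S(\pi)[1]\to A(\pi)[1],
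\end{equation}
and $\res$ commutes with $L$.

Since $\cL$ is trivialized off $\HH_n$, its Chern class lifts to a class with supports $c:\Lambda_{\HH_n}\to\Lambda[2]$. Tensoring $c$ with $g^*\pi$ and pushing forward gives
$$\gys:S(\pi)[1]\to y^*R(\pi)[2],\qquad\gys\circ\res=L.$$

\begin{prop}\label{commute}
There are isomorphisms, compatible with $L$,
$$S(\Psi^+\pi)\simeq\Psi R(\pi),\qquad S(\Phi^+V)\simeq\Phi S(V),$$
$$y_!S(V)[1]\simeq R(\ind_{P_n}^{G_n}V),\qquad y_*S(V)[1]\simeq R(\Ind_{P_n}^{G_n}V).$$
\end{prop}

\begin{proof}
The first is proper base change in the second description of (\ref{incidence}).

Along $[*/P_n]\to[*/G_n]$, the two direct images are compact induction and smooth induction. So the last two isomorphisms follow from the first description, by proper base change and by smooth base change along $g$ respectively.

For the second, consider
$$Y_{n+1}\times_{B_n}\HH_n=\HH_{n+1}\times_{[*/P_{n+1}]}[*/P_nU].$$
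Both sides classify an extension $\widetilde\cE$ of $\cE$ by $\cO$ which is not split, a modification $\cE'\subset\cE$, and a nonzero section $s$ of $\cE'$. Let $\widetilde\cE'\subset\widetilde\cE$ be the preimage of $\cE'$. The lifts of $s$ to $\widetilde\cE$ are its lifts to $\widetilde\cE'$. Hence the sheaf attached to the representation $V\otimes\psi$ of $P_nU$ is $g'^*V\otimes\Lambda_\psi$. Push this sheaf forward to $Y_{n+1,C}$ with proper supports, and shift by $n-1$. The left side gives $\Phi S(V)$, and the right side gives $S(\Phi^+V)$. The line bundle $\cL$ is the same on both sides.
\end{proof}

\begin{prop}\label{extreme}
Let $m\ge2$ and $n=mr$. Let $v\in\bl(\rho,m)$ be of finite length and not generic.
\begin{enumerate}
\item[(i)] For every $P_n$-subrepresentation $V\subset v$, the complex $S(V)$ belongs to $\cD(Y_n)$ and lies in degrees $[2-m,m-2]$.
\item[(ii)] The map $\res:y^*R^{1-m}(v)\to S^{2-m}(v)$ is injective, and $A(v)$ lies in degrees $\ge2-m$.
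\item[(iii)] The map $\gys:S^{m-2}(v)\to y^*R^{m-1}(v)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Each nonzero derivative of $V$ lies in a block $\bl(\rho,m')$ with $1\le m'\le m-1$. Apply \ref{commute}, \ref{amplitude} and \ref{Phi}(i) to the filtration of \ref{mir}.

(ii) By (i), $\res$ is a map of sheaves on $Y_n$. So its kernel is $y^*M$ for a subrepresentation $M$ of $R^{1-m}(v)$. Since $S(v)$ lies in degrees $\geq2-m$, the morphism $y^*M[m-1]\to S(v)[1]$ is zero. By adjunction and \ref{commute}, $M$ maps to zero in $R^{1-m}(\Ind_{P_n}^{G_n}v)$. But $v$ embeds in the component of $\Ind_{P_n}^{G_n}v$ in $\bl(\rho,m)$, and $R^{1-m}$ is left exact on this block. So $M=0$. The bound on $A(v)$ follows from (\ref{triangle}).

(iii) The cokernel is $y^*M$ for a quotient $M$ of $R^{m-1}(v)$. Since $S(v)$ lies in degrees $\le m-2$, the composite
$$S(v)[1]\to y^*R(v)[2]\to y^*M[3-m]$$
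is zero. Put $\mathcal C=\ind_{P_n}^{G_n}\Lambda=C_c^\infty(K^n\setminus\{0\})$, and let $\chi$ be the character $\cH^2(y_!\Lambda)$. Apply $y_!$, followed by the truncation $y_!\Lambda[2]\to\chi$. We find that the composite
\begin{equation}\label{trace}
R(\mathcal C\otimes v)\to\chi\otimes R(v)\to\chi\otimes M[1-m]
\end{equation}
is zero. By the projection formula, its first arrow is induced by the map of sheaves $\theta:g^*\mathcal C\to f^*\chi$ obtained by pushing $c$ forward to $\PP_n$.

Both sheaves are overconvergent, so we may compute $\theta$ at a geometric point of rank one. There the map $\DD=\BC(\cE)\to\cL\simeq\mathbb A^1$ is a torsor under $H^0(\cE')=K^n$, and $c$ is the pullback of the class of the origin. The stalk of $\theta$ is a map
$$C_c^\infty(K^n\setminus\{0\})\to H^2_c(\DD^*)=H^2_c(\DD).$$
Let $U\subset K^n$ be a lattice. The quotient $\DD/U$ is \'etale over $\mathbb A^1$, so it is a smooth connected curve. All its points have the same nonzero class in $H^2_c(\DD/U)$. This group injects into $H^2_c(\DD)$, because $U$ is pro-$p$. For $x\notin U$, the image of $1_{x+U}$ under $\theta$ is the class of the point $x+U$. So the stalk of $\theta$ is a nonzero Haar measure.

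Thus $\theta$ is the pullback of the integration map $\mathcal C\to\nu$, followed by an isomorphism. The first arrow of (\ref{trace}) is then induced by the surjection $\mathcal C\otimes v\to\nu\otimes v$. By \ref{amplitude} it is surjective in degree $m-1$. Hence $M=0$.
\end{proof}

\subsection{Parabolic induction}

\begin{prop}\label{eis}
Let $n=n_1+n_2$, and let $\pi_1$ be a representation of $G_{n_1}$. There are triangulated functors
$$E:\cD(B_{n_2})\to\cD(B_n),\qquad E^\circ:\cD(Y_{n_2,C})\to\cD(Y_{n,C})$$
with the following properties, for every representation $\pi_2$ of $G_{n_2}$.
\begin{enumerate}
\item[(i)] The functor $E$ extends to the products with $X$, with $E(\tau\boxtimes\sigma)=E(\tau)\boxtimes\sigma$. We have $R(\pi_1\times\pi_2)\simeq E(R(\pi_2))$, compatibly with $W_K$ and $L$.
\item[(ii)] If $n_2\ge2$, then $E^\circ A(\pi_2)\simeq A(\pi_1\times\pi_2)$. Moreover $E^\circ S(\pi_2)\simeq S(V)$ for a $P_n$-subrepresentation $V$ of $\pi_1\times\pi_2$.
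\end{enumerate}
\end{prop}

\begin{proof}
Let $u:\mathrm{Gr}\to B_n$ classify the fibrewise trivial subbundles $\cN\subset\cE$ of rank $n_1$. It is open in a space of sections of a Grassmann bundle, and $u_!$ is defined; see \cite[IV.4.2]{FS}. By \ref{bundles}, $\cE/\cN$ gives a map $w:\mathrm{Gr}\to B_{n_2}$. If $Q$ is the parabolic subgroup of type $(n_1,n_2)$, then
$$\PP_n\times_{[*/G_n]}[*/Q]=\mathrm{Gr}\times_{B_{n_2}}\PP_{n_2}.$$
Indeed, both sides classify the chains $\cN\subset\cE'\subset\cE$, and $\cL$ is the same on both.

We have $\pi_1\times\pi_2=\Ind_Q^{G_n}(\pi_1\nu^{n_2/2}\boxtimes\pi_2\nu^{-n_1/2})$. By \ref{bundles}, the factor $\nu^{-n_1/2}$ contributes a character of $D_{n_2}^\times$ and the twist $(-n_1/2)$. This twist compensates the difference between the normalizations of $R$ in ranks $n$ and $n_2$. Let $\cF$ be the sheaf on $\mathrm{Gr}$ attached to $\pi_1\nu^{n_2/2}$ and to that character. Base change gives (i), with $E=u_!(\cF\otimes w^*-)[n_1]$.

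Let $\mathrm{Gr}^\circ\subset Y_n\times_{B_n}\mathrm{Gr}$ be the open locus where the image $\bar s$ of $s$ in $\cE/\cN$ is nonzero. It has maps $u^\circ$ to $Y_n$ and $w^\circ$ to $Y_{n_2}$. Put $E^\circ=u^\circ_!(\cF\otimes w^{\circ*}-)[n_1]$.

We have $s\notin\cE'$ if and only if $\bar s\notin\cE'/\cN$. This gives the first formula in (ii). The locus where $s\in\cE'$ and $\bar s\ne0$ gives the second. There $V$ consists of the sections with compact support in the open set of subspaces of $K^n$ which do not contain $e_1$.
\end{proof}

Let $N(\pi)$ be the cone of $L:R(\pi)\to R(\pi)[2](1)$. It is a triangulated functor of $\pi$, since it is obtained by tensoring $g^*\pi$ with the cone of $c_1(\cL)$. D\'evissage and \ref{eis}(i) give the following.

\begin{cor}\label{galois}
Let $\pi_1,\pi_2$ have finite length, and let $\sigma$ be an irreducible representation of $W_K$. If $\sigma$ does not occur in the cohomology of $R(\pi_2)$, it does not occur in that of $R(\pi_1\times\pi_2)$. The same holds with $N$ in place of $R$.
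\end{cor}

\section{Proof of the main theorem}

\subsection{Super-Speh representations}

\begin{theo}\label{HL}
Let $\pi=Z[0,m-1]$ and $\tau=\tau_{[0,m-1]}$.
\begin{enumerate}
\item[(i)] We have $R^{1-m}(\pi)\simeq\tau\otimes\sigma_{m-1}$. For $0\le i\le m-1$, the map
$$L^i:R^{1-m}(\pi)\to R^{1-m+2i}(\pi)(i)$$
is an isomorphism. All other $R^j(\pi)$ vanish.
\item[(ii)] If $m\ge2$, then
$$S(\pi)\simeq\bigoplus_{i=0}^{m-2}y^*\tau^{\oplus r}[m-2-2i],\qquad A(\pi)\simeq y^*\tau^{\oplus r}[1-m].$$
\end{enumerate}
\end{theo}

By \ref{corr}, part (i) contains Theorem \ref{A}(a). It also implies that the powers of $L$, applied to the lowest cohomology group, give an isomorphism
\begin{equation}\label{split}
R(\pi)\simeq\bigoplus_{i=0}^{m-1}\tau^{\oplus r}[m-1-2i]\quad\text{in }\cD(B_{mr}).
\end{equation}

\begin{proof}
We use induction on $m$, for all $\rho$ at once. The case $m=1$ follows from \ref{amplitude} and (\ref{euler}). Let $m\ge2$ and $n=mr$.

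\smallskip
\emph{Step 1: classes coming from characteristic zero.}
Lift $\rho$ to an integral $\ell$-adic cuspidal representation. The corresponding representation $\tilde\pi=Z(\widetilde\Delta)$ has a lattice $\omega$ with reduction $\pi$, over a discrete valuation ring with residue field $\Lambda$ (\cite[\S2.2]{D2}, \cite{MS}). The complex $R_\omega$ has finitely generated cohomology, and its generic and special fibres are $R_{\tilde\pi}$ and $R_\pi$ \cite[\S2.1]{D3}.

The work of Boyer \cite{B1} and Dat \cite[Thm A and \S4]{D1} shows that $R_{\tilde\pi}$ has cohomology $\tilde\tau\otimes\tilde\sigma_{m-1-i}$ in degree $1-m+2i$, for $0\le i\le m-1$. Here $\tilde\tau$ and $\tilde\sigma_i$ reduce to $\tau$ and $\sigma_i$. Since $R^{-m}(\pi)=0$, the module $R^{1-m}_\omega$ is torsion free. The universal coefficient sequence now gives
\begin{equation}\label{ends}
\tau\otimes\sigma_{m-1}\hookrightarrow R^{1-m}(\pi),\qquad R^{m-1}(\pi)\twoheadrightarrow\tau\otimes\sigma_0.
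\end{equation}

\smallskip
\emph{Step 2: the cohomology of the hyperplanes.}
Let $\pi'$ be as in (\ref{spehmir}), and let $\tau'$ be the corresponding representation of $D^\times_{n-r}$. For $1\le k\le r$, put $\cK_k=\Phi^{k-1}\Psi\tau'$. By \ref{Phi}(i), this is a sheaf on $Y_{n-r+k}$. By \ref{commute} and the induction hypothesis,
\begin{equation}\label{Sk}
S\bigl((\Phi^+)^{k-1}\Psi^+\pi'\bigr)\simeq\Phi^{k-1}\Psi R(\pi')\simeq\bigoplus_{i=0}^{m-2}\cK_k^{\oplus r}[m-2-2i].
\end{equation}

The compact induction of $(\Phi^+)^{k-1}\Psi^+\pi'$ to $G_{n-r+k}$ is parabolically induced from the Gelfand--Graev representation of $G_k$ and a twist of $\pi'$. If $k<r$, it is killed by $R$, by \ref{support}(ii). So $y_!\cK_k=0$ for $k<r$, by \ref{commute}. Put $\cK=\cK_r$. Parts (ii) and (iii) of \ref{Phi} give
$$\End(\cK)=\Lambda.$$
For $k=r$, formula (\ref{Sk}) describes $S(\pi)$. By the induction hypothesis, $L^{m-2}:S^{2-m}(\pi)\to S^{m-2}(\pi)$ is an isomorphism.

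\smallskip
\emph{Step 3: hard Lefschetz between the extreme degrees.}
The sheaf $y^*\tau$ on $Y_n$ is simple. By \ref{extreme}(ii) and (\ref{ends}), it embeds in $\cK^{\oplus r}$, hence in $\cK$. By \ref{extreme}(iii) and (\ref{ends}), it is a quotient of $\cK^{\oplus r}$, hence of $\cK$. The composite
$$\cK\twoheadrightarrow y^*\tau\hookrightarrow\cK$$
is nonzero, so it is invertible by Step 2. Thus $\cK\simeq y^*\tau$, which proves the formula for $S(\pi)$.

Now $S^{2-m}(\pi)$ has length $r$. So the first map in (\ref{ends}) is bijective, and so is $\res$ in degree $1-m$. It follows that
$$L^{m-1}=\gys\circ L^{m-2}\circ\res:\ y^*R^{1-m}(\pi)\to y^*R^{m-1}(\pi)$$
is surjective. By (\ref{ends}) its target has length at least $r$, so it is bijective. Hence the maps $L^i$ in (i) are injective. Also, $\res$ is surjective in every degree, because $S^*(\pi)$ is generated under $L$ by its lowest term.

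\smallskip
\emph{Step 4: weak Lefschetz.}
We show that $A(\pi)$ lies in degrees $\ge0$, using the resolution of \ref{resol}.

Fix $1\le a\le m-2$ and put $b=m-a$, so that $2\le b<m$. Let $E^\circ$ be the functor attached to $\xi_a$ in \ref{eis}, and put $\cG=E^\circ(y^*\tau_{[a,m-1]})$. By the induction hypothesis, $\cG[b-2]$ is a summand of $E^\circ S(Z[a,m-1])$. This complex is $S(V)$ for a $P_n$-subrepresentation $V$ of $I_a$, and $I_a$ is not generic. So \ref{extreme}(i) shows that $\cG$ lies in degrees $\ge b-m=-a$. By the induction hypothesis again,
$$A(I_a)\simeq\cG^{\oplus r}[1-b]$$
lies in degrees $\ge b-1-a$.

The term $I_a$ sits in degree $a-1$ of the resolution. It therefore contributes to $A(\pi)$ only in degrees $\ge b-2\ge0$. The last term $v$ sits in degree $m-2$, and by \ref{extreme}(ii) it also contributes only in degrees $\ge0$. This proves the claim.

\smallskip
\emph{Step 5: conclusion.}
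By Step 4, $\res:y^*R^j(\pi)\to S^{j+1}(\pi)$ is injective for $j<0$. So the graded subspace $\bigoplus_iL^iR^{1-m}(\pi)$ is all of $R^*(\pi)$ in negative degrees. The same holds for $\pi^\vee$. By (\ref{dual}) and a comparison of dimensions, the subspace is also all of $R^*(\pi)$ in positive degrees. The Euler characteristic (\ref{euler}) gives equality in degree $0$. This proves (i).

Finally, $\res$ is now bijective in all degrees other than $m-1$, and its target vanishes in that degree. So (\ref{triangle}) gives the formula for $A(\pi)$.
\end{proof}

\begin{cor}
For $\omega$ as in Step 1, the cohomology of $R_\omega$ is torsion free, and $L^j:R^{-j}_\omega\to R^j_\omega(j)$ is an isomorphism for all $j\ge0$.
\end{cor}

\begin{proof}
Torsion would contribute to two consecutive degrees of $R^*(\pi)$. The second claim follows from Nakayama's lemma.
\end{proof}

\subsection{Multiplicity free supports}

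We keep the notation of \ref{regular}. For $I\in\cP$, put $T(I)=\{0\}$ if $m<o(\rho)$, and $T(I)=\widetilde\Sigma\setminus I$ if $m=o(\rho)$. Write $\tau_j=\tau_{[j,j+m-1]}$. The super-Speh representations $\pi_J$ with $J\supset I$ are the $Z[j,j+m-1]$ with $j\in T(I)$. The $\tau_j$ for $j\in T(I)$ are pairwise distinct, and so are $\sigma_0,\dots,\sigma_{m-1}$.

For unipotent representations with $e=d$, the next statement is proved in \cite[\S4]{D5} by computing Ext groups.

\begin{theo}\label{reg}
The constituents of $R^*(\pi_I)$ are the $\tau_j\otimes\sigma_i$ with $j\in T(I)$ and $0\le i<m$. Each occurs once, in a degree congruent to $|I|$ modulo $2$. The constituent $\tau_j\otimes\sigma_i$ occurs in $\ker L$ if and only if $i\notin I$.
\end{theo}

\begin{proof}
\emph{Possible constituents.}
Suppose an irreducible representation $\tau\otimes\sigma$ occurs in $R^*(\pi_I)$, and $\mm_I$ has at least two segments. Their parameters are disjoint, so we can order the factors of $\iota_I$ so that $\sigma$ is not in the parameter of the last one. By \ref{HL} and \ref{galois}, $\sigma$ does not occur in $R^*(\iota_I)$. By \ref{comb}(i), $\tau\otimes\sigma$ must then occur in $R^*(\pi_J)$ for some $J\supsetneq I$. Repeating the argument, we reach a super-Speh representation. So only the listed constituents can occur.

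\smallskip
\emph{Multiplicities and degrees.}
Replacing $\rho$ by $\rho_j$, we may assume that $j=0$ and $I\subset\Sigma$. Let $\mu_i^t(\pi)$ be the multiplicity of $\tau_0\otimes\sigma_i$ in $R^t(\pi)$. By the previous paragraph, $\mu^t_i(\pi_J)=0$ whenever $0\in J$.

Let $k\in\Sigma\setminus I$, and let $\pi',\pi''$ be as in \ref{comb}(ii). If $i<k$, then $\sigma_i$ does not occur in $R^*(\pi'')$, hence not in $R^*(\pi'\times\pi'')$. If $i\ge k$, it does not occur in $R^*(\pi''\times\pi')$. The long exact sequences attached to \ref{comb}(ii) give
$$\mu_i^t(\pi_I)=\begin{cases}\mu_i^{t+1}(\pi_{I\cup\{k\}})&\text{if }i<k,\\ \mu_i^{t-1}(\pi_{I\cup\{k\}})&\text{if }i\ge k.\end{cases}$$
For $I=\Sigma$, Theorem \ref{HL} says that $\tau_0\otimes\sigma_i$ occurs once, in degree $m-1-2i$. By descending induction on $I$, it occurs once in $R^*(\pi_I)$, in degree
$$t_i=|I|-2\,|I\cap\{1,\dots,i\}|.$$

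\smallskip
\emph{The operator.}
Keep $j=0$. If $i\in\Sigma\setminus I$, then $t_{i-1}=t_i$. So $\tau_0\otimes\sigma_i$ does not occur in $R^{t_i+2}(\pi_I)(1)$, and it must occur in $\ker L$. The same holds for $i=0$, because $t_0$ is the largest of the $t_i$.

Let $i\in I$. By \ref{HL}, the cohomology of $N(Z[a,b])$ involves only $\sigma_a$ and $\sigma_{b+1}$. No segment of $\mm_I$ begins with $\rho_i$ or ends with $\rho_{i-1}$. By \ref{galois}, $\sigma_i$ therefore does not occur in the cohomology of $N(\iota_I)$. By \ref{comb}(i) and descending induction on the sets $I$ containing $i$, it does not occur in the cohomology of $N(\pi_I)$. In particular it does not occur in $\ker L$.
\end{proof}

\subsection{End of the proof}

\para{Proof of Theorem \ref{A}}
Case (a) is contained in Theorem \ref{HL}. If the support of $\pi$ is not that of a segment, then $R_\pi=0$ by \ref{support}, and $\LJ(\pi)=0$ by (\ref{euler}). So in case (b) we may assume that $\pi=\pi_I$.

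By \ref{reg} and (\ref{euler}), we have $\LJ(\pi_I)=\pm\sum_{j\in T(I)}\tau_j$. Since $R^*(\pi_I)$ is multiplicity free, \ref{reg} also determines the kernels of all powers of $L$. Namely, $\tau_j\otimes\sigma_i$ occurs in $\ker L^k$ unless $i,i-1,\dots,i-k+1$ all belong to $I$. By \ref{corr}, the same is true of the right side of (\ref{dat}). \qed

\para{Proof of Theorem \ref{B}}
Assume $e\ge d$. As above, we may suppose that $\pi$ has the support of a segment $[0,m-1]$, with $d=mr$. If $\rho\nu^i\simeq\rho$ with $i>0$, comparing central characters gives $q^{ir}\equiv1\pmod\ell$. Then $ir\ge e\geq mr$. So $o(\rho)\ge m$, and Theorem \ref{A}(b) applies.

If $1<e<d$, apply the following proposition to the trivial character of $G_1$, with $m=d$. \qed

\begin{prop}\label{sharp}
Suppose $1<o(\rho)<m$. There is an irreducible representation $\pi$ with the support of $Z[0,m-1]$ such that $\LJ(\pi)=0$ and $R_\pi\ne0$.
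\end{prop}

\begin{proof}
Put $o=o(\rho)$ and $b=m-o$. Let $\kappa$ be the representation $\pi_\emptyset$ with support $\rho_0+\dots+\rho_{o-1}$. No word $w$ has $J(w)=\emptyset$ in this case, so the proof of \ref{comb} shows that $\kappa$ is cuspidal. Put $\pi=Z[0,b-1]\times\kappa$. The cuspidal supports of the two factors are inertially disjoint, so $\pi$ is irreducible (\cite[V.3]{V2}, \cite{MS}). It is properly induced, so $\LJ(\pi)=0$.

By \ref{reg}, $R(\kappa)$ is concentrated in degree $0$. Its $D_{or}^\times$-constituents are the $\tau_j=\tau_{[j,j+o-1]}$, which are permuted transitively by twisting. Since $\kappa\nu\simeq\kappa$, each $\tau_j$ is a subrepresentation of $R^0(\kappa)$.

Let $E$ be the functor attached to $Z[0,b-1]$ in \ref{eis}. By (\ref{split}),
$$R\bigl(Z[0,b-1]\times Z[j,j+o-1]\bigr)\simeq\bigoplus_{i=0}^{o-1}E(\tau_j)^{\oplus r}[o-1-2i].$$
By \ref{amplitude}, each $E(\tau_j)$ therefore lies in degrees $\ge-b$. For $j=b$ the product contains $Z[0,m-1]$, so its $R^{1-m}$ is nonzero. Thus $\cH^{-b}E(\tau_b)\ne0$. By the bound on degrees, this group injects into $\cH^{-b}E(R(\kappa))=R^{-b}(\pi)$.
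\end{proof}

\para{Remark on the remaining representations}
The only representations not covered by Theorem \ref{A} and Lemma \ref{support} are those which are not super-Speh and have the support of a segment of length $m>o(\rho)$. If $o(\rho)>1$, Proposition \ref{sharp} shows that each such support carries a representation violating (\ref{dat}). For $q\equiv1\pmod\ell$ and $d=3$, Dat had already found cancellation in (\ref{euler}); see \cite[\S1.1]{D3}. We do not determine which individual representations with these supports satisfy the formula.

\end{document}
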